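\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\WG}{{\mathcal W}_G}
\newcommand{\Hn}{{\mathcal H}^n}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\area}{\operatorname{area}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Lagrangian barriers in arbitrary symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Lagrangian barrier theorem of Biran and Lu for every
symplectic manifold, with no K\"ahler, rationality or compactness
assumption. The complement of the barrier has small displacement energy
after stabilization. For this stronger property on a closed manifold, our
barriers have the least possible order of volume.
\end{abstract}

\maketitle

\section{Main Results}

Symplectic manifolds in this paper are connected and have no boundary, but
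they need not be compact. The ball of capacity $c$ is
$B^{2n}(c)=\{z\in\C^n\,|\,\pi|z|^2\le c\}$, and the Gromov width $\WG(U)$
is the supremum of the capacities of the balls that embed symplectically
into $U$. A {\it Lagrangian barrier} is a Lagrangian CW-complex that meets
all symplectic balls above some size.

Biran \cite{Bi} discovered that a closed K\"ahler manifold with rational
class contains barriers for arbitrarily small balls, provided that
$\dim_\R M\le6$ or $\omega|_{\pi_2(M)}=0$. Lu \cite{Lu} removed this
proviso. Their barrier is the skeleton of a smooth polarization of high
degree. By the work of Donaldson \cite{Do} and Giroux \cite{Gi}, the same
construction applies to all closed symplectic manifolds with rational
class; see the account in \cite[\S1]{OS}. An irrational class has only
singular polarizations, and then the complement of the skeleton is no longer
a disc bundle. Skeleta of singular polarizations were studied by Opshtein
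and Schlenk \cite{OS} in dimension four, and by Gathercole \cite{Ga} in
rationally connected projective varieties. The paper \cite{OS} also
announces results on complements of polarizing divisors. We do not use
polarizations, and we need no hypothesis on the manifold.

\begin{theorem}\label{t:balls}
Let $(M^{2n},\omega)$ be any symplectic manifold and let $\epsilon>0$. Then
$M$ contains a Lagrangian CW-complex that meets the image of every
symplectic embedding $B^{2n}(\epsilon)\to M$. It is a closed subset, it is
locally finite, and it is finite if $M$ is compact.
\end{theorem}

We deduce this from a statement that concerns all compact subsets of the
complement. The {\it displacement energy} $e(Z)$ of a compact subset $Z$ of
a symplectic manifold $X$ is the infimum of $\max F-\min F$ over the
compactly supported Hamiltonians $F:[0,1]\times X\to\R$ whose time-one map
sends $Z$ into $X\setminus Z$. For an open set $U\subset M$ put
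$$
\tilde e(U)=\sup\{e(K\times Q)\,|\,K\subset U\ \text{and}\ Q\subset\R^4\
\text{compact}\},
$$
the displacement taking place in $M\times\R^4$.

For closed $M$ we use two more quantities. The Hofer--Zehnder capacity
$c^\circ_{HZ}(U)$ is the supremum of $\max H$ over the functions $H\ge0$
that have compact support in $U$, attain their maximum on a nonempty open
set, and have no nonconstant periodic orbit of period $\le1$ that is
contractible in $M$. It is at least $\WG(U)$. For a closed Lagrangian
submanifold $L$ and a compatible almost complex structure $J$, the number
$\hbar(L,J)\in(0,\infty]$ is the least area of a nonconstant
$J$-holomorphic sphere, or disc with boundary on $L$.

\begin{theorem}\label{t:energy}
For every symplectic manifold $(M^{2n},\omega)$ and every $\epsilon>0$
there is a Lagrangian CW-complex $\triangle_\epsilon\subset M$, closed and
locally finite, such that
$$\tilde e(M\setminus\triangle_\epsilon)\le\epsilon.$$
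If $M$ is closed, then also
$c^\circ_{HZ}(M\setminus\triangle_\epsilon)\le\epsilon$, and
$\triangle_\epsilon$ meets every closed Lagrangian submanifold $L$ that has
$\hbar(L,J)>\epsilon$ for some compatible $J$.
\end{theorem}

In the rational case, an intersection theorem for Lagrangian submanifolds
similar to the last assertion is recorded in \cite[\S1]{OS}. Our next result
says that neither the dimension of $\triangle_\epsilon$ nor the order of its
volume can be lowered. We write $\Hn$ for the $n$-dimensional Hausdorff
measure.

\begin{theorem}\label{t:size}
Let $(M^{2n},\omega)$ be closed, with a fixed Riemannian metric. There are
constants $\epsilon_0,C_1,C_2>0$ such that for $0<\epsilon<\epsilon_0$:
\begin{enumerate}
\item[(i)] the complex in Theorem \ref{t:energy} can be chosen with
$\Hn(\triangle_\epsilon)\le C_1\epsilon^{-n/2}$;
\item[(ii)] every closed set $\triangle\subset M$ with
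$\tilde e(M\setminus\triangle)\le\epsilon$ has
$\Hn(\triangle)\ge C_2\epsilon^{-n/2}$.
\end{enumerate}
\end{theorem}

Our barriers are assembled from a local model, for which we can compute the
width exactly. Let $D\subset\C$ be the interior of a piecewise smooth Jordan
curve. As in \cite{OS}, a {\it grid} in $D$ is a finite connected graph
$\Gamma$ with smooth edges such that
$\partial D\subset\Gamma\subset\overline D$. The components of
$D\setminus\Gamma$ are open discs, called {\it faces}. The largest area of a
face is the {\it mesh} of $\Gamma$.

\begin{theorem}\label{t:product}
For $1\le i\le n$ let $\Gamma_i$ be a grid of mesh $a_i$ in $D_i$. Put
$a=a_1+\dots+a_n$ and $U=\prod D_i\setminus\prod\Gamma_i\subset\C^n$. Then
every compact subset of $U$ has displacement energy at most $a$ in $\C^n$.
If $\area D_i\ge a$ for all $i$, then $\WG(U)=a$.
\end{theorem}

For $n=2$ and regular grids, Opshtein and Schlenk \cite{OS} prove more than
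this upper bound: they embed $U$ into the cylinder of capacity $a$. Products
of graphs appear earlier as rigid sets in the work of Entov and Polterovich
\cite{EP}.

We point out what is not proved here. Our complexes are not constructed as
skeleta, so Lu's bound for the skeleton of a given polarization is a
separate statement. We do not know whether Theorem \ref{t:size}(ii) holds
with $\WG$ in place of $\tilde e$. Nor do we know whether the barrier in
Theorem \ref{t:balls} can always be a smooth submanifold. In Theorem
\ref{t:energy} it cannot always be one: a closed embedded $1$-manifold in
the $2$-torus misses some noncontractible embedded circle $L$, and
$\hbar(L,J)=\infty$.

\section{Proof of Theorems}

The main task is Theorem \ref{t:energy}. We cover $M$ by Darboux charts and
put a product of fine grids in each chart. The grids in different charts
need not match in any way. After stabilization, a compact set that avoids
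the grids can be moved out of any one chart with little energy (Lemma
\ref{l:local}). The key step is that such a set can then be displaced from
itself with little energy (Lemma \ref{l:global}). These arguments are
elementary, and holomorphic curves are needed only for the applications. We
borrow three devices: the commutator estimate of Eliashberg and Polterovich
\cite{ElP}, Banyaga's fragmentation \cite{Ba}, and the suspension of loops,
used for stable displacement in \cite{Po}. The use of a positive
contractible loop in Lemma \ref{l:global} is inspired by \cite{EKP}.

We use the terminology of \cite{Bi}. A {\it Lagrangian CW-complex} in
$M^{2n}$ is a topologically embedded, connected CW-complex of dimension $n$
whose open cells are smoothly embedded isotropic submanifolds. In \cite{Bi}
it is finite. When $M$ is not compact we ask instead that it be closed and
that its cells form a locally finite family in $M$.

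Our sign convention is that $F(q,p)$ on $(\R^2,dq\wedge dp)$ generates
$\dot q=F_p$, $\dot p=-F_q$. If $F_t$ and $F'_t$ generate $f^t$ and
$f'^t$, then $F_t+F'_t\circ(f^t)^{-1}$ generates $f^tf'^t$, and
$-F_t\circ f^t$ generates $(f^t)^{-1}$. It is convenient to admit every
Hamiltonian that generates an isotopy of the whole manifold $X$, whether or
not its support is compact. For the time-one map $\phi$ of such a
Hamiltonian, let $\|\phi\|\in[0,\infty]$ be the infimum of $\sup F-\inf F$
over all such $F:[0,1]\times X\to\R$ with time-one map $\phi$. Then
$$
\|\phi\psi\|\le\|\phi\|+\|\psi\|,\qquad \|\phi^{-1}\|=\|\phi\|,\qquad
\|g\phi g^{-1}\|=\|\phi\|
$$
for every symplectomorphism $g$. Consequently
\begin{equation}\label{e:comm}
\|g\phi^{-1}g^{-1}\phi\|\le2\|\phi\|,\qquad
\|\phi g^{-1}\phi^{-1}g\|\le2\|\phi\|.
\end{equation}
If $\phi$ displaces a compact set $Z$, then $e(Z)\le\|\phi\|$. Indeed, we
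may add a constant to $F$ so that $\inf F\le0\le\sup F$, and then cut $F$
off outside a neighborhood of the trace of $Z$.

We shall use the following standard consequence of Moser's theorem. Two
finite families of disjoint smooth closed discs in a connected open subset
of $\C$, with matching areas, differ by a compactly supported area
preserving diffeomorphism of that subset.

In the next two lemmas $\Gamma_i$ is a grid of mesh $a_i$ in $D_i$, and
$\Omega_i\supset\overline{D_i}$ is an open square with
$\area\Omega_i>2\area D_i$. We put $P=\prod\overline{D_i}$,
$\Omega=\prod\Omega_i$ and $a=a_1+\dots+a_n$.

\begin{lemma}\label{l:cells}
Let $Y\subset\Omega$ be a compact set such that each $z\in Y$ has
$z_i\in D_i\setminus\Gamma_i$ for at least one $i$. Then there is
$H\in C_c^\infty(\Omega)$ with $0\le H\le a$ whose time-one map $h$
satisfies $h(Y)\cap P=\emptyset$.
\end{lemma}

\begin{proof}
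First let $n=1$, and drop the index $i$. Let $b_1,\dots,b_m\le a$ be the
areas of the faces. Choose a smooth closed disc $A_l$ in the $l$-th face so
that $Y\subset\bigcup A_l$. Since
$\area(\Omega\setminus\overline D)>\area D$, there are disjoint smooth
closed discs $A_l'\subset\Omega\setminus\overline D$ with
$\area A'_l=\area A_l$.

Divide the rectangle $R=(0,2)\times(0,b_1+\dots+b_m)$ into strips
$R_l=(0,2)\times(y_l,y_l+b_l)$. In the left half of $R_l$ take a smooth
closed disc $E_l$ with $\area E_l=\area A_l<b_l$, and put
$E_l'=E_l+(1,0)$. Let $\kappa_l\in C_c^\infty(R_l)$ take values in $[0,1]$
and equal $1$ near the convex hull of $E_l\cup E_l'$. The function
$\sum_l(y-y_l)\kappa_l(x,y)$ takes values in $[0,a]$, and its time-one map
sends each $E_l$ to $E_l'$. As $\area R=2\area D<\area\Omega$, the rectangle
embeds symplectically into $\Omega$. By Moser's theorem we can arrange that
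$E_l$ goes to $A_l$ and $E_l'$ to $A_l'$. The transported function is the
required $H$.

Now let $n$ be arbitrary. By compactness there are compact sets
$Y_i\subset D_i\setminus\Gamma_i$ such that each $z\in Y$ has $z_i\in Y_i$
for some $i$. The first case gives $H_i\in C_c^\infty(\Omega_i)$ with
$0\le H_i\le a_i$ whose time-one map sends $Y_i$ off $\overline{D_i}$. So
the time-one map of $\sum H_i(z_i)$ sends $Y$ off $P$. Multiply this sum by
a cut-off function on $\Omega$ that equals $1$ near the trace of $Y$.
\end{proof}

\begin{lemma}\label{l:local}
Let $\iota:\Omega\to M^{2n}$ be a symplectic embedding, and let $K\subset M$
be a compact set disjoint from $\iota(\prod\Gamma_i)$. For all compact sets
$Q,Q^+\subset\R^2$ there is a Hamiltonian diffeomorphism $\beta$ of
$M\times\R^2$ with
$$
\|\beta\|\le2a,\qquad\beta(K\times Q)\cap(\iota(P)\times Q^+)=\emptyset.
$$
\end{lemma}

\begin{proof}
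We identify $\Omega$ with its image. Choose open neighborhoods
$V_i\subset\Omega_i$ of $\Gamma_i$ with $K\cap\prod V_i=\emptyset$. Let
$\tau_i\in C_c^\infty(V_i)$ equal $1$ on an open neighborhood $V_i'$ of
$\Gamma_i$, and let $\chi_i\in C_c^\infty(D_i\cup V_i')$ equal $1$ on
$\overline{D_i}$. Near every point one of $\tau_i,\chi_i$ is constant.
Hence the functions
$$\rho=\prod\chi_i(z_i),\qquad\sigma=\prod\tau_i(z_i),$$
extended by zero to $M$, Poisson commute. They satisfy $\rho=1$ on $P$ and
$\sigma=0$ on $K$. The flow $\phi_G^t$ of $G=\rho(1-\sigma)$ preserves both
$\rho$ and $\sigma$. Therefore
\begin{equation}\label{e:G}
x\in K\ \text{and}\ \phi_G^t(x)\in P\ \text{for some }t
\quad\Longrightarrow\quad G(x)=1.
\end{equation}
The Hamiltonian $TqG(x)$ on $M\times\R^2$ has the time-one map
$$s(x,q,p)=\bigl(\phi_G^{Tq}(x),\,q,\,p-TG(x)\bigr).$$
Take $T$ so large that $Q-(0,T)$ is disjoint from $Q^+$. By (\ref{e:G}),
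the set $s(K\times Q)$ is then disjoint from $P\times Q^+$.

The set $Y=\supp G$ lies in $\prod(D_i\cup V_i')$ and misses $\prod V_i'$,
so Lemma \ref{l:cells} applies to it. Let $h$ be the resulting map, acting
on the first factor of $M\times\R^2$. Then $\|h\|\le a$. The map
$hs^{-1}h^{-1}$ is the identity outside $h(Y)\times\R^2$, so it fixes
$P\times\R^2$ pointwise. Thus $\beta=(hs^{-1}h^{-1})s$ also moves
$K\times Q$ off $P\times Q^+$, and $\|\beta\|\le2a$ by (\ref{e:comm}).
\end{proof}

The next lemma passes from local to global information. The product of the
isotopies in it fixes $Z$, but it is generated there by a positive
Hamiltonian. We turn this positivity into a displacement.

\begin{lemma}\label{l:global}
Let $Z$ be a compact subset of a noncompact symplectic manifold $X$. Let
$g_1^t,\dots,g_N^t$, $0\le t\le\delta$, be isotopies generated by
Hamiltonians supported in compact sets $S_1,\dots,S_N$. Assume that the
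compactly supported Hamiltonian of $g_1^t\cdots g_N^t$ equals $1$ near $Z$
for all $t$. Assume also that there are Hamiltonian diffeomorphisms
$\beta_\nu$ of $X$ with
$$
\beta_\nu(Z)\cap S_\nu=\emptyset\quad(1\le\nu\le N),\qquad
\sum_\nu\|\beta_\nu\|<\delta.
$$
Then $e(Z\times Q)\le3\delta$ in $X\times\R^2$ for every compact
$Q\subset\R^2$.
\end{lemma}

\begin{proof}
Choose $c_\nu>\|\beta_\nu\|$ with $c:=\sum c_\nu<\delta$, and isotopies
$\beta_\nu^t$, $0\le t\le1$, ending at $\beta_\nu$ and generated by
Hamiltonians with values in $[0,c_\nu]$.

{\it Step 1: suspension.} Let $(\theta,p)$ be the coordinates on $\R^2$.
Suppose that $F_t$ generates $f^t$ for $0\le t\le T$, and let
$\lambda:\R\to[0,T]$ be smooth. Define
\begin{equation}\label{e:susp}
\hat f(x,\theta,p)=\Bigl(f^{\lambda(\theta)}(x),\ \theta,\
p-\lambda'(\theta)F_{\lambda(\theta)}\bigl(f^{\lambda(\theta)}(x)\bigr)
\Bigr).
\end{equation}
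This is the time-one map of the Hamiltonian
$\lambda(\theta)F_{s\lambda(\theta)}(x)$, $0\le s\le1$. Indeed, along its
flow $\theta$ is constant, $x(s)=f^{s\lambda}(x)$, and
$$
\dot p=-\lambda'\bigl(F_{s\lambda}
+s\lambda(\partial_tF)_{s\lambda}\bigr)(x(s))
=-\lambda'\frac{d}{ds}\bigl(sF_{s\lambda}(x(s))\bigr).
$$
For fixed $\lambda$, the formula for the Hamiltonian of a product shows that
the suspension of a product is the product of the suspensions.

Choose smooth $4$-periodic functions $\lambda:\R\to[0,\delta]$ and
$\mu:\R\to[0,1]$, monotone on each interval $[l,l+1]$ with $l$ an integer,
as follows.
$$
\begin{array}{c|cccc}
\theta&[0,1]&[1,2]&[2,3]&[3,4]\\ \hline
\lambda&0\nearrow\delta&\delta&\delta\searrow0&0\\
\mu&1&1\searrow0&0&0\nearrow1
\end{array}
$$
Let $\hat g_\nu$ be the suspension of $g_\nu^t$ by $\lambda$, and
$\hat\beta_\nu$ the suspension of $\beta_\nu^t$ by $\mu$. Then
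$\|\hat\beta_\nu\|\le c_\nu$. Put
$$
\psi_\nu=\hat\beta_\nu^{-1}\hat g_\nu^{-1}\hat\beta_\nu,\qquad
\Psi=\hat g_1\cdots\hat g_N\,\psi_N\cdots\psi_1.
$$
All these maps preserve $\theta$.

{\it Step 2: the energy of $\Psi$.} Let
$\Psi_\nu=\hat g_\nu\cdots\hat g_N\psi_N\cdots\psi_\nu$ and
$\Psi_{N+1}={\rm id}$. Then
$$
\Psi_\nu=\bigl(\hat g_\nu\Psi_{\nu+1}\hat g_\nu^{-1}\bigr)
\bigl(\hat g_\nu\hat\beta_\nu^{-1}\hat g_\nu^{-1}\hat\beta_\nu\bigr).
$$
By (\ref{e:comm}) we have $\|\Psi_\nu\|\le\|\Psi_{\nu+1}\|+2c_\nu$. Hence
$\|\Psi\|\le2c$.

{\it Step 3: the effect of $\Psi$ on $p$.} Let $x\in Z$. We follow the point
$(x,\theta,p)$, with $\theta$ taken modulo $4$.

If $\theta\in[0,1]$, then $\hat\beta_\nu$ sends the point to
$(\beta_\nu(x),\theta,p)$. This is fixed by $\hat g_\nu$, because
$\beta_\nu(x)\notin S_\nu$. So every $\psi_\nu$ fixes $(x,\theta,p)$. The
Hamiltonian of $g_1^t\cdots g_N^t$ is $1$ near $Z$, and therefore
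$\Psi(x,\theta,p)=(x,\theta,p-\lambda'(\theta))$.

If $\theta\in[1,2]$, then $\lambda'=0$ and the maps $\hat g_\nu^{\pm1}$
preserve $p$. By (\ref{e:susp}), on the whole slice with this value of
$\theta$, the map $\hat\beta_\nu$ raises $p$ by at most $c_\nu|\mu'|$, and
$\hat\beta_\nu^{-1}$ does not raise it. So $\Psi$ raises $p$ by at most
$c|\mu'|=-c\mu'$.

If $\theta\in[2,3]$, every $\hat\beta_\nu$ is the identity on the slice. If
$\theta\in[3,4]$, every $\hat g_\nu$ is. In both cases $\Psi$ is the
identity on the slice.

Let $m$ be the smooth $4$-periodic function that equals $\lambda'$ on
$[0,1]$, $c\mu'$ on $[1,2]$ and $0$ on $[2,4]$. We have shown that
$$
p\circ\Psi\le p-m(\theta)\quad\text{on }Z\times\R^2,
\qquad\text{and}\qquad\int_0^4m\,d\theta=\delta-c>0.
$$

{\it Step 4: averaging.} Let $\gamma=(\delta-c)/4$, and let $u(\theta)$ be a
primitive of $\gamma-m$. It is periodic. Its oscillation is at most its
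total decrease over a period, which is
$\int_0^4\max(m-\gamma,0)\,d\theta\le\delta$. The time-one map $\phi_u$ of
the Hamiltonian $u$ replaces $p$ by $p-\gamma+m(\theta)$. Thus
$\Phi=\phi_u\Psi$ satisfies
$$
\|\Phi\|\le\delta+2c<3\delta,\qquad
p\circ\Phi\le p-\gamma\quad\text{on }Z\times\R^2.
$$
So $\Phi$ displaces the product of $Z$ with the infinite strip
$\R\times[0,\gamma/2]$. An affine symplectomorphism of $\R^2$ carries any
given compact $Q$ into this strip, and the lemma follows.
\end{proof}

The isotopies $g_\nu^t$ come from fragmentation. It is essential that the
number of factors in each chart is fixed before the compact set is given.

\begin{lemma}\label{l:frag}
Let $\{U_j\}$ be a locally finite cover of $M$ by relatively compact open
sets. There are integers $r_j\ge0$ with the following property. For all
compact sets $K\subset M$ and $Q\subset\R^2$ there are a compact set
$Q^+\subset\R^2$ and Hamiltonian isotopies $g_1^t,\dots,g_N^t$,
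$0\le t\le1$, of $M\times\R^2$ such that:
\begin{enumerate}
\item the Hamiltonian of $g_\nu^t$ is supported in $U_{j(\nu)}\times Q^+$,
and each index $j$ occurs at most $r_j$ times as $j(\nu)$;
\item the compactly supported Hamiltonian of $g_1^t\cdots g_N^t$ equals $1$
near $K\times Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a partition of unity $\{\rho_j\}$ with $\supp\rho_j\subset U_j$. First
consider one function $H\in C_c^\infty(M)$. Let $j_1,\dots,j_s$ be the
indices with $\rho_jH\not\equiv0$, and put
$F_l=(\rho_{j_1}+\dots+\rho_{j_l})H$. Thus $F_0=0$ and $F_s=H$. Choose a
positive integer $m=m(H)$ such that, for every $l$ and all $|t|\le1/m$, the
time-$t$ map of $F_{l-1}$ sends $\supp(\rho_{j_l}H)$ into $U_{j_l}$.

Let $w\in C_c^\infty(\R^2)$ take values in $[0,1]$, and let $\phi_l^t$ be
the flow of $F_l(x)w(y)$ on $M\times\R^2$. This flow preserves $w(y)$ and
moves $x$ by the time-$tw(y)$ map of $F_l$. The isotopy
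$\xi_l^t=(\phi_{l-1}^t)^{-1}\phi_l^t$ is generated by
$(\rho_{j_l}Hw)\circ\phi_{l-1}^t$. For $0\le t\le1/m$ this function is
supported in $U_{j_l}\times\supp w$. The flow of $Hw$ is
\begin{equation}\label{e:frag}
\phi_s^t=\bigl(\xi_1^{t/m}\cdots\xi_s^{t/m}\bigr)^m,\qquad0\le t\le1.
\end{equation}
Each of the indices $j_l$ is used $m$ times, and $m$ does not depend on $w$.

Now take a proper smooth function $f:M\to[0,\infty)$ and a locally finite
partition of unity $\{\kappa_k\}_{k\ge1}$ on $\R$ with compact supports. The
functions $H_k=\kappa_k\circ f$ have compact support, Poisson commute, and
have sum $1$. Let $r_j$ be the sum of the $m(H_k)$ over the finitely many
$k$ with $\rho_jH_k\not\equiv0$.

Given $K$ and $Q$, choose $k_0$ with $H_1+\dots+H_{k_0}=1$ near $K$. Choose
$w$ equal to $1$ near $Q$, and put $Q^+=\supp w$. The functions $H_kw$
Poisson commute. So the product of their flows for $k\le k_0$ is generated
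by $(H_1+\dots+H_{k_0})w$, which is $1$ near $K\times Q$. Expanding each of
these flows by (\ref{e:frag}) gives the isotopies $g_\nu^t$.
\end{proof}

To pass from $\tilde e$ to other invariants we quote three energy
inequalities. Some of them are stated in the literature for the norm
$\int_0^1(\max F_t-\min F_t)\,dt$. This does not exceed $\max F-\min F$, so
they hold for our $e$ as well.
\begin{itemize}
\item[(E1)] (Lalonde and McDuff \cite[Theorem 1.1]{LM}) In any symplectic
manifold, a compact set $Z$ containing a symplectic ball of capacity $c$ has
$e(Z)\ge c/2$. In $\C^n$ one has $e(Z)\ge c$, by Hofer \cite{Ho}.
\item[(E2)] (Usher \cite{Us}) In a closed symplectic manifold, every
function $H$ as in the definition of $c^\circ_{HZ}$ satisfies
$\max H\le e(\supp H)$.
\item[(E3)] (Chekanov \cite{Ch}) A closed Lagrangian submanifold $L$ of a
geometrically bounded $(X,\omega,J)$ has $e(L)\ge\hbar(L,J)$.
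\end{itemize}

\begin{lemma}\label{l:conseq}
Every open set $U\subset M$ has $\WG(U)\le2\tilde e(U)$. If $M$ is closed,
then $c^\circ_{HZ}(U)\le\tilde e(U)$, and $\hbar(L,J)\le\tilde e(U)$ for
every closed Lagrangian submanifold $L\subset U$ and every compatible $J$.
\end{lemma}

\begin{proof}
If $K\subset U$ is a symplectic ball of capacity $c$, then $K\times B^4(c)$
contains a symplectic ball $B^{2n+4}(c)$. So (E1) gives $c\le2\tilde e(U)$.

Let $M$ be closed, and let $H$ be as in the definition of
$c^\circ_{HZ}(U)$, with maximum $b>0$. On a large ball in $\R^4$ there is a
compactly supported function $H'$ of the same kind, also with maximum $b$.
For small $\eta>0$ take a smooth $f:\R\to[0,\infty)$ with $f=0$ on
$(-\infty,b+\eta]$, $0\le f'\le1$ and $f(2b)\ge b-2\eta$. The function
$F(x,y)=f(H(x)+H'(y))$ is supported in $\supp H\times\supp H'$ and is
maximal on an open set. Each of its orbits is an orbit of the product flow,
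traversed with a constant speed in $[0,1]$. Hence $F$ has no nonconstant
contractible orbit of period $\le1$. A compactly supported Hamiltonian that
displaces $\supp F$ in $M\times\R^4$ can be regarded as a Hamiltonian on
$M\times T^4$ for a large torus $T^4$. So (E2) gives
$b-2\eta\le\tilde e(U)$.

Finally, let $T_R\subset\C^2$ be the product of two round circles that each
enclose area $R$. Projecting holomorphic curves to the two factors of
$M\times\C^2$, we see that
$\hbar(L\times T_R,J\oplus i)\ge\min\{\hbar(L,J),R\}$. Apply (E3) and let
$R\to\infty$.
\end{proof}

\noindent{\it Proof of Theorems \ref{t:balls} and \ref{t:energy}}.\hspace{2mm}
Write $S(\ell)=\{x+iy\,|\,|x|,|y|<\ell\}$. By Darboux's theorem there are
symplectic embeddings $\iota_j:S(4\ell_j)^n\to M$, $j=1,2,\dots$, whose
images form a locally finite family and for which the sets
$U_j=\iota_j(S(\ell_j)^n)$ cover $M$. If $M$ is compact, the family is
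finite. Let $r_j$ be the integers of Lemma \ref{l:frag} for this cover. Put
$\delta=\min\{1,\epsilon/3\}$ and choose positive integers $k_j$ so large
that the numbers $a_j=(4\ell_j/k_j)^2$ satisfy
\begin{equation}\label{e:mesh}
\sum_j2n\,r_ja_j<\delta.
\end{equation}
Let $\Gamma^j$ be the grid that divides $S(2\ell_j)$ into $k_j^2$ equal
squares. Its mesh is $a_j$. For a vector $v_j\in S(\ell_j)^n$, to be chosen
below, put
$$
\triangle^j=\iota_j\bigl((\Gamma^j)^n+v_j\bigr),\qquad
P_j=\iota_j\bigl(\overline{S(2\ell_j)}{}^{\,n}+v_j\bigr).
$$
Then $U_j\subset P_j$. Since $\area S(4\ell_j)=4\area S(2\ell_j)$, Lemma
\ref{l:local} applies in each chart, with $a=na_j$.

We first prove the energy estimate. Let $K\subset M$ be compact and disjoint
from all the $\triangle^j$, and let $Q_1,Q_2\subset\R^2$ be compact. Apply
Lemma \ref{l:frag} to $K$ and $Q_1$, and restrict the isotopies $g_\nu^t$ to
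$0\le t\le\delta$. Put
$$X=M\times\R^2,\qquad Z=K\times Q_1,\qquad S_\nu=P_{j(\nu)}\times Q^+.$$
Lemma \ref{l:local} provides maps $\beta_\nu$ with
$\beta_\nu(Z)\cap S_\nu=\emptyset$ and $\|\beta_\nu\|\le2na_{j(\nu)}$. By
(\ref{e:mesh}) we have $\sum\|\beta_\nu\|<\delta$. Lemma \ref{l:global} now
gives
$$e(K\times Q_1\times Q_2)\le3\delta\le\epsilon.$$
Hence $\tilde e(M\setminus\triangle)\le\epsilon$ for every closed set
$\triangle$ that contains all the $\triangle^j$.

It remains to find such a set that is a Lagrangian CW-complex. Each
$\triangle^j$ is a finite connected cubical complex of dimension $n$. Its
cells are products of vertices and edges, so they are isotropic. By Sard's
theorem we can choose the $v_j$ one after another so that the open cells of
$\triangle^j$ are transverse to those of $\triangle^i$ for all $i<j$. Then
$\triangle^i\cap\triangle^j$ consists of transverse intersection points of
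open $n$-cells. It is compact and discrete, hence finite.

Whenever $U_i$ meets $U_j$ but $\triangle^i$ misses $\triangle^j$, join the
two complexes by a smooth embedded arc in $P_i\cup P_j$ or in a small
neighborhood of it within the two charts. We put these arcs in general
position, so that each of them meets the complexes and the other arcs in
finitely many points. Their lengths can be bounded in terms of the two
charts alone. Let $\triangle_\epsilon$ be the union of the $\triangle^j$ and
the arcs. It is closed and connected.

Each piece of this union meets the other pieces in finitely many points. We
make these points into vertices. For $\triangle^j$ this is done by inserting
their coordinates as new vertices of the $n$ factor graphs. Then
$\triangle_\epsilon$ is a locally finite union of finite complexes that meet
only at vertices. So it is a Lagrangian CW-complex, finite if $M$ is
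compact.

Lemma \ref{l:conseq} gives the remaining assertions of Theorem
\ref{t:energy}. It also gives
$\WG(M\setminus\triangle_{\epsilon/3})\le2\epsilon/3<\epsilon$, which proves
Theorem \ref{t:balls}.\hfill$\Box$\vspace{2mm}

\noindent{\it Proof of Theorem \ref{t:size}}.\hspace{2mm}
(i) The finitely many charts and the numbers $r_j$ do not depend on
$\epsilon$. For small $\epsilon$, condition (\ref{e:mesh}) therefore holds
with all $k_j$ equal to one integer $k=O(\epsilon^{-1/2})$. The grid
$\Gamma^j$ has length $8(k+1)\ell_j$, so $\Hn(\triangle^j)=O(k^n)$. The arcs
contribute nothing if $n\ge2$, and a bounded amount if $n=1$.

(ii) Identify a subset of $M$ symplectically with the closed Euclidean ball
$\{|z|\le3r_0\}$. Fix a compatible $J$ on $M$ that is standard on this ball.
For $|v|\le r_0$ and $\sqrt n\,r\le r_0$, the Lagrangian torus
$$T_v=v+\{|z_1|=\dots=|z_n|=r\}$$
lies in $\{|z|\le2r_0\}$. A nonconstant $J$-holomorphic disc on $T_v$ that
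stays in the chart has area a positive multiple of $\pi r^2$. A disc that
leaves the chart passes through a point with $|z|=5r_0/2$, so its area is at
least $\pi r_0^2/4$ by the monotonicity formula. The areas of nonconstant
$J$-holomorphic spheres in $M$ have a positive lower bound. Hence
$\hbar(T_v,J)\ge\pi r^2$ for all small $r$, uniformly in $v$.

Take $\pi r^2=2\epsilon$. By Lemma \ref{l:conseq} every $T_v$ meets
$\triangle'=\triangle\cap\{|z|\le2r_0\}$. In other words, the difference set
$\triangle'-T_0$ contains the ball $\{|v|\le r_0\}$. Cover $\triangle'$ by
countably many sets $A_l$ of Euclidean diameters $d_l<r$. Each $A_l-T_0$
lies in a product of $n$ annuli of area $4\pi rd_l$. Therefore
$$\operatorname{vol}\{|v|\le r_0\}\le(4\pi r)^n\sum_ld_l^{\,n}.$$
So the Euclidean $\Hn$-measure of $\triangle'$ is at least a positive
constant times $r^{-n}$. On the chart the Euclidean metric is comparable
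with the given one, and (ii) follows.\hfill$\Box$\vspace{2mm}

\noindent{\it Proof of Theorem \ref{t:product}}.\hspace{2mm}
A compact set $Y\subset U$ satisfies the hypothesis of Lemma \ref{l:cells}
for large squares $\Omega_i$, and $Y\subset P$. Hence $e(Y)\le a$. Hofer's
inequality in (E1) then gives $\WG(U)\le a$.

Suppose that $\area D_i\ge a$ for all $i$, and let $0<c<a$. Choose
$0<a_i'<a_i$ with $\sum a_i'>c$. By Moser's theorem there is a
symplectomorphism $\varphi_i$ from the round open disc
$\{\pi|z|^2<\area D_i\}$ onto $D_i$ that sends $B^2(a_i')$ into a face of
area $a_i$. Every $z\in B^{2n}(c)$ has $\pi|z_i|^2<a_i'$ for some $i$, and
then $\varphi_i(z_i)\notin\Gamma_i$. Thus
$\varphi_1\times\dots\times\varphi_n$ embeds $B^{2n}(c)$ into $U$, and
$\WG(U)=a$.\hfill$\Box$

\end{document}
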